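# Almost polynomial linear programs for perfect graphs: clique containers and nonnegative rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stable set polytope of a perfect graph on $n$ vertices has a semidefinite formulation of size $n+1$. In 1988 Yannakakis constructed a linear formulation of size $n^{O(\log n)}$ and asked whether polynomial size is possible. His question concerns the nonnegative rank of the matrix that records which cliques miss which stable sets. We prove that this nonnegative rank, and hence the extension complexity of the polytope, is at most $n^{O((\log\log n)^2)}$ for every perfect graph. The factorization comes from a deterministic protocol for the clique versus stable set problem that uses $O(\log n\,(\log\log n)^2)$ bits. This is optimal up to the factor $(\log\log n)^2$, whereas general graphs require nearly $\log^2 n$ bits.

The main tool is a container theorem for cliques in sparse graphs with no odd hole. Outside one much sparser set, every clique lies in a member of a family of small sets, and the size of this family does not depend on $n$. Whether a polynomial bound holds remains open.

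## 1 Introduction

**Preliminaries.** The nonnegative rank $\operatorname{rank}_+(M)$ of a nonnegative matrix $M$ counts the terms in a shortest decomposition $M=\sum_i u_iv_i^T$ with $u_i,v_i\ge 0$. The extension complexity $\operatorname{xc}(P)$ of a polytope $P$ is the least number of inequalities in a linear system that projects onto $P$. Yannakakis [Yan91] showed that the second quantity is governed by the first, applied to the slack matrix of $P$. This connection motivated the study of lower bounds on nonnegative rank, such as the self-scaled bound $\tau_+$ of Fawzi and Parrilo [FP14]. His questions about the traveling salesman and matching polytopes were answered by exponential lower bounds [FMP+15, Rot17]. This paper is about his question on perfect graphs.

**Perfect graphs.** Let $G$ be a graph on $n$ vertices. Define a matrix with rows indexed by the cliques $K$ of $G$ and columns indexed by its stable sets $S$:
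$$M_G(K,S)=1-|K\cap S|.$$
This is a $0/1$ matrix of rank at most $n+1$. Let $\operatorname{STAB}(G)$ be the convex hull of the incidence vectors of the stable sets.

The graph is *perfect* if the chromatic number of each induced subgraph equals its clique number. In that case $\operatorname{STAB}(G)$ is described by $x\ge0$ and the clique inequalities $\sum_{v\in K}x_v\le 1$ [Chv75]. A nonnegative factorization $M_G=\sum_{i=1}^r u_iv_i^T$ then gives
$$\operatorname{STAB}(G)=\Big\{x\ge 0\;:\;\exists z\in\mathbb R^r_+\ \text{ with }\ \sum_{v\in K}x_v+\sum_{i=1}^r u_i(K)z_i=1\ \text{ for all cliques }K\Big\},$$
and therefore
$$\operatorname{xc}(\operatorname{STAB}(G))\le \operatorname{rank}_+(M_G)+n. \tag{1}$$
The same polytope has a semidefinite lift of size $n+1$ [GLS86]. It is thus a basic test of how much is lost when semidefinite programs are replaced by linear ones.

Factorizations of $M_G$ can be obtained from the *clique versus stable set problem*. Alice holds a clique $K$, Bob holds a stable set $S$, and they must decide whether the two sets meet. A deterministic protocol with $c$ bits partitions $M_G$ into at most $2^c$ constant rectangles, so
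$$\operatorname{rank}_+(M_G)\le 2^c. \tag{2}$$
Yannakakis gave a protocol with $O(\log^2n)$ bits for every graph. This yields his bound $n^{O(\log n)}$.

**Main result.** We replace one of the two factors $\log n$ by $(\log\log n)^2$.

**Theorem 1.** *For every perfect graph $G$ on $n\ge4$ vertices, the clique versus stable set problem has a deterministic protocol with $O(\log n\,(\log\log n)^2)$ bits. Consequently*
$$\operatorname{rank}_+(M_G)\le n^{O((\log\log n)^2)}\qquad\text{and}\qquad \operatorname{xc}(\operatorname{STAB}(G))\le n^{O((\log\log n)^2)}.$$
*The implied constants are absolute.*

Every graph requires at least $\log n$ bits, since on singletons the problem is equality testing. The communication bound is therefore tight up to the factor $(\log\log n)^2$.

**Earlier work.** To our knowledge, Yannakakis' bounds were the best available for the class of all perfect graphs. For general graphs they are essentially optimal, both for communication [GPW18] and for nonnegative rank [Göö15, BBG+21].

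Better bounds were known for subclasses. Yannakakis gave polynomial formulations for comparability graphs. Hu and Laurent [HL19] bounded the extension complexity in terms of the depth of a decomposition into basic perfect graphs. For the weaker task of covering the ones of $M_G$ by rectangles, Lagoutte and Trunck [LT16] proved a polynomial bound for perfect graphs with no balanced skew partition.

Another approach, due to Bousquet, Lagoutte and Thomassé [BLT14], recurses on two sets of linear size with all edges or no edges between them. Fox [Fox06] showed that perfect graphs need not contain such a pair. Scott, Seymour and Spirkl [SSS23] proved that they contain one of size $n^{1-o(1)}$, by building holes in sparse expanding graphs. Their work is the closest precedent for Section 2.

**Idea of the proof.** Suppose the players know a few stable sets and cliques whose union contains $K\cap S$. Then they can finish cheaply: Alice names her vertex in each stable set, and Bob names his in each clique.

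We approach this situation through approximations. Stable sets are replaced by *sparse* sets, in which each vertex has a neighborhood of small weight. Cliques are replaced by sparse sets of the complement. The proof has three ingredients.

- Rödl's theorem supplies a moderately sparse set of constant weight, in the graph or in its complement.
- Our container theorem lets a player turn an $\varepsilon$-sparse set into an $\varepsilon^2$-sparse one with $O(\log(1/\varepsilon))$ bits, up to an exceptional set of weight $\varepsilon^{\Omega(1)}$. This uses the absence of odd holes.
- Perfection allows $2k$ sparse sets to be replaced by $k$ sparse sets that cover most vertices about half as often. This needs no communication.

A recursion with multiplicative weights combines these steps. Each level doubles the number of bits of precision and keeps the number of sets fixed. After about $\log\log n$ levels, the sparse sets are true stable sets and cliques. The strong perfect graph theorem is not used.

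**Organization.** Section 2 proves the container theorem. Section 3 shows how to find and merge sparse sets. Section 4 constructs the protocol and proves Theorem 1. Section 5 compares the result with existing lower bounds on nonnegative rank.

**Notations.** Logarithms written $\log$ have base 2. The complement of $G=(V,E)$ is $\bar G$, and $G[A]$ is the subgraph induced on $A$. We write $N(v)$ for the set of neighbors of $v$, and put $N(A)=\bigcup_{v\in A}N(v)$ and $N[A]=A\cup N(A)$. Two sets $A,B$ are *anticomplete* if $B\cap N[A]=\emptyset$.

A path $P$ is identified with its vertex set, so its length is $|P|-1$. A *hole* is an induced cycle of length at least 4. We use two standard facts about a perfect graph $G$ [Lov72].

- **(P1)** The complement $\bar G$ is perfect. Neither $G$ nor $\bar G$ has an odd hole.
- **(P2)** Let $g:V\to\mathbb Z_{\ge0}$ have sum at most $k$ on every clique. Then there are $k$ stable sets such that each vertex $v$ lies in at least $g(v)$ of them.

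## 2 Containers for cliques

### 2.1 Definitions

**Definition 1.** A *weighting* of a set $U$ of vertices is a function $w$ from $U$ to the positive rationals with total weight $w(U)\le1$. A set $A\subseteq U$ is *$\varepsilon$-sparse* (in $G$, for $w$) if
$$w(N(v)\cap A)\le\varepsilon\qquad\text{for all } v\in A.$$

Throughout this section $\eta\le 1/100$ is the reciprocal of a positive integer. We have not optimized the exponents.

**Theorem 2.** *Let $G=(V,E)$ have no odd hole, and let $w$ be a weighting for which $V$ is $\eta^{25}$-sparse. Then there are an $\eta^{50}$-sparse set $Z$ and a family $\mathcal F$ of at most $\eta^{-120}$ sets, each of weight at most $12\eta$, such that for every clique $K$ the set $K\setminus Z$ is contained in a member of $\mathcal F$.*

*Example.* Suppose $G$ is the comparability graph of a partial order. Repeatedly choose a remaining vertex $x$ such that the remaining vertices above it, or those below it, weigh more than $\eta^{50}/2$, and remove those vertices. There are at most $2\eta^{-50}$ choices, and the final set $Z$ is $\eta^{50}$-sparse. By transitivity, the part of a chain outside $Z$ lies in $\{v>x\}\cup\{v<x'\}$ for two of the chosen vertices $x,x'$. In the general proof, the parity of an induced path takes the place of these two directions.

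### 2.2 Well-connected graphs

The next two lemmas are standard arguments from graph partitioning; compare [LR99].

**Definition 2.** A weighted graph is *$\eta$-connected* if
$$w(X)\ge\eta\, w(A)w(B)$$
for every partition of its vertices into sets $A,X,B$ with $A$ anticomplete to $B$.

Since weights are positive, an $\eta$-connected graph is connected.

**Lemma 1.** *For every graph $G$ with a weighting $w$, there is a set $F$ with $w(F)\le\eta$ such that every component of $G-F$ is $\eta$-connected for $w$.*

*Proof.* Choose $F$ to minimize $w(F)+\frac\eta2\sum_C w(C)^2$, where $C$ ranges over the components of $G-F$. Comparison with the empty set gives $w(F)\le\eta$. If a component had a partition $A,X,B$ violating Definition 2, adding $X$ to $F$ would change the objective by at most $w(X)-\eta w(A)w(B)<0$. ∎

**Lemma 2.** *Let $G$ be $\eta$-connected, let $A$ and $F$ be disjoint sets, and let $D\ge1$ be an integer. Let $B$ consist of the vertices of $G-F$ that have no path of length at most $D$ to $A$ in $G-F$. Then*
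$$\eta\,w(A)w(B)\le w(F)+1/D.$$

*Proof.* For some $i\in\{1,\dots,D\}$, the vertices at distance exactly $i$ from $A$ in $G-F$ weigh at most $1/D$. Together with $F$, they separate the vertices at smaller distance from all the others. Apply Definition 2 to this partition. ∎

We will also use the following observation. Disjoint sets that each weigh at most $\eta$ can be grouped greedily into at most $\eta^{-1}+1$ groups that each weigh at most $2\eta$.

### 2.3 The well-connected case

**Proposition 1.** *In the setting of Theorem 2, assume also that $G$ is $\eta$-connected, that $|V|\ge2$, and that $w(V)>\eta$. Then the conclusion holds with at most $\eta^{-118}$ sets, each of weight at most $11\eta$.*

*Proof.* Put
$$\varepsilon=\eta^{25},\qquad \delta=\eta^{50},\qquad D=\eta^{-7}.$$
Every vertex has a neighbor, and so weighs at most $\varepsilon$. Hence
$$w(N[A])\le 2\varepsilon|A|\qquad\text{for all }A\subseteq V. \tag{3}$$

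The plan is to join each relevant vertex to a fixed vertex $q$ by two paths that together form a hole. An edge between two such vertices then produces an odd cycle, and the chords of that cycle determine the containers.

**Step 1: two anticomplete regions.** Grow a connected set $H_0$ one vertex at a time until $w(N[H_0])\ge\eta^4$. By (3), we have $w(N[H_0])\le2\eta^4$.

Start with $X=V\setminus N[H_0]$, and repeat the following while $X$ is not $\delta$-sparse. Choose $x\in X$ with $w(N(x)\cap X)>\delta$, and let $B_r$ be the ball of radius $r$ around $x$ in $G[X]$. Take the least $r\ge1$ with
$$w(B_{r+1}\setminus B_r)\le\eta^4w(B_r).$$
Record $B_r$ and delete $B_{r+1}$ from $X$. By minimality $(1+\eta^4)^{r-1}\delta\le1$, so
$$r\le1+100\eta^{-4}\ln(1/\eta)\le\eta^{-6}.$$

The recorded balls and the final set $X$ are pairwise anticomplete. The vertices outside their union weigh at most $3\eta^4$, so their total weight $m$ is at least $3\eta/4$. Let $C$ be the heaviest of these sets.

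If $w(C)<m/3$, the sets can be divided into two groups that each weigh at least $m/3\ge\eta/4$. Definition 2 then gives $3\eta^4\ge\eta^3/16$, which is false. Thus $w(C)\ge\eta/4$. By Definition 2 again, the other sets have total weight at most $12\eta^2$. Hence
$$w(V\setminus C)\le12\eta^2+3\eta^4\le\eta. \tag{4}$$

If $C$ is the final set $X$, take $Z=C$ and $\mathcal F=\{V\setminus C\}$, and we are done. Otherwise $C$ is a ball, and $G[C]$ has diameter at most $2\eta^{-6}$.

Take a shortest path in $G$ from $H_0$ to $C$. It has length at least 2. Let $q$ be its last vertex outside $C$, and obtain $H$ by adding to $H_0$ the vertices that precede $q$. Then:

- $H$ is connected and anticomplete to $C$;
- $q\notin H\cup C$, and $q$ has neighbors in both $H$ and $C$;
- $w(N[H])\ge\eta^4$.

**Step 2: paths through $C$.** A *stem* is an induced path with at most $D$ vertices that starts at $q$ and has all its other vertices in $C$. Every vertex of $C$ is the end of a stem, namely a shortest path to it in $G[C\cup\{q\}]$.

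Start with $Z=C\setminus N[q]$, and repeat the following while $Z$ is not $\delta$-sparse. Choose $x\in Z$ with $w(N(x)\cap Z)>\delta$, fix a stem ending at $x$, and remove $N(x)$ from $Z$. For each removed vertex $y$, let $P_y$ be the initial segment of this stem that ends at its first vertex adjacent to $y$.

The final set $Z$ is $\delta$-sparse, and it is the set $Z$ of the statement. Let $Y$ be the set of removed vertices, so that
$$C\subseteq Z\cup Y\cup N[q]. \tag{5}$$
For $y\in Y$ we have $y\notin P_y$. Indeed, if $y$ lies on the chosen stem, then its predecessor is adjacent to it. Appending $y$ to $P_y$ gives an induced path from $q$ to $y$ of length $|P_y|\ge2$.

There are at most $1/\delta$ rounds. The collection $\mathcal P=\{P_y:y\in Y\}$ therefore satisfies
$$|\mathcal P|\le D/\delta=\eta^{-57}.$$
By (3), each $P\in\mathcal P$ has $w(N[P])\le2\eta^{18}$.

**Step 3: paths through $H$.** Call a vertex $u$ *popular* if
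$$w(\{y\in Y:u\in N[P_y]\})>\eta^{10}.$$
Let $F_0$ be the set of popular vertices. Double counting gives
$$\eta^{10}w(F_0)\le\sum_{y\in Y}w(y)\,w(N[P_y])\le2\eta^{18},$$
so $w(F_0)\le2\eta^8$.

A *connector* is a connected set of at most $D+1$ vertices that meets $N[H]$ and contains no popular vertex. A connector $T$ *serves* $y\in Y$ if $T$ is anticomplete to $P_y$ and contains a neighbor of $y$.

Consider first the vertices that no connector serves. For $P\in\mathcal P$, put $F=F_0\cup N[P]$ and $A=N[H]\setminus F$. Then $w(F)\le\eta^7$ and $w(A)\ge\eta^4/2$. Let $L(P)$ consist of $F$ and all vertices with no path of length at most $D$ to $A$ in $G-F$. Lemma 2 gives
$$w(L(P))\le\eta^7+4\eta^2\le\eta.$$
We claim that
$$\text{if no connector serves }y,\ \text{ then }\ N[y]\subseteq L(P_y). \tag{6}$$
Certainly $y\in N[P_y]\subseteq L(P_y)$. A neighbor of $y$ outside $L(P_y)$ would have a path of length at most $D$ to $N[H]$ that avoids $F_0\cup N[P_y]$. This path would be a connector serving $y$, which proves (6).

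Now fix an ordering of the connectors. For each served vertex $y$, let $T_y$ be the first connector that serves it. Each class $\{y:T_y=T\}$ lies in $N[T]$, and so weighs at most $\eta$ by (3). Group these classes into at most $\eta^{-1}+1$ *buckets* of weight at most $2\eta$.

For $P\in\mathcal P$, define the set of vertices whose connector touches $P$:
$$\Gamma(P)=\{y'\in Y\text{ served}\;:\;T_{y'}\cap N[P]\ne\emptyset\}.$$
Since connectors contain no popular vertex,
$$\sum_{y\in Y}w(y)\,w(\Gamma(P_y))=\sum_{y'\text{ served}}w(y')\,w(\{y\in Y:T_{y'}\cap N[P_y]\neq\emptyset\})\le(D+1)\eta^{10}\le2\eta^3.$$
By Markov's inequality, the set
$$Y_{\rm bad}=\{y\in Y:w(\Gamma(P_y))>\eta\}$$
has weight at most $2\eta^2\le\eta$.

**Step 4: parity.** This is the only step that uses the absence of odd holes.

**Lemma 3.** *Let $y,y'\in Y$ be adjacent served vertices with $|P_y|\equiv|P_{y'}|\pmod2$. If $T_{y'}$ comes strictly before $T_y$, then $y'\in N[P_y]\cup\Gamma(P_y)$.*

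*Proof of Lemma 3.* Write $T=T_{y'}$. The set $H\cup T$ is connected, and both $q$ and $y'$ have neighbors in it. Neither of them belongs to it, because they lie outside $H$ and inside $N[P_{y'}]$. Let $R$ be a shortest path from $q$ to $y'$ with interior in $H\cup T$. It is induced and has length $r\ge2$.

The set $H$ is anticomplete to $C$, and $T$ is anticomplete to $P_{y'}$. So the interior of $R$ is anticomplete to $P_{y'}\setminus\{q\}$. Therefore $R$ and the path obtained by appending $y'$ to $P_{y'}$ form a hole. It follows that
$$|P_{y'}|+r\ \text{ is even}. \tag{7}$$

Suppose that $y'\notin N[P_y]\cup\Gamma(P_y)$. Then both $y'$ and $T$ are anticomplete to $P_y$. In particular $y\notin T$. The connector $T$ comes before $T_y$, so it does not serve $y$, and hence $y$ has no neighbor in $T$. Also $y\in C\setminus N[q]$, so $y$ is anticomplete to $H\cup\{q\}$.

Follow $P_y$ from $q$, continue to $y$ and then to $y'$, and return to $q$ along $R$. The interior of $R$ is anticomplete to $(P_y\setminus\{q\})\cup\{y\}$, and $y'$ is anticomplete to $P_y$. So this is an induced cycle. Its length $|P_y|+1+r$ is at least 5, and is odd by (7). This contradicts the hypothesis on $G$. ∎

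**Step 5: the containers.** A *piece* is a set of one of the following forms:

- the empty set;
- $L(P)$, where $P\in\mathcal P$;
- $B\cup N[P]\cup\Gamma(P)$, where $B$ is a bucket and $P\in\mathcal P$ satisfies $w(\Gamma(P))\le\eta$.

Each piece weighs at most $4\eta$. The number of pieces is at most $1+\eta^{-57}(\eta^{-1}+2)\le\eta^{-59}$.

Let $Q\subseteq Y\setminus Y_{\rm bad}$ be a nonempty clique on which $|P_y|$ has constant parity. We show that $Q$ lies in one piece. If some $y\in Q$ is not served, then $Q\subseteq N[y]\subseteq L(P_y)$ by (6). Otherwise choose $y\in Q$ with $T_y$ as late as possible. A vertex of $Q$ with the same connector lies in the bucket of $y$. Every other vertex of $Q$ lies in $N[P_y]\cup\Gamma(P_y)$ by Lemma 3.

Let $\mathcal F$ consist of all unions of two pieces with the fixed set $(V\setminus C)\cup N[q]\cup Y_{\rm bad}$. By (3) and (4), the fixed set weighs at most $3\eta$. Thus $\mathcal F$ has at most $\eta^{-118}$ members, each of weight at most $11\eta$.

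For a clique $K$, split $K\cap(Y\setminus Y_{\rm bad})$ into its two parity classes. Each class lies in a piece. By (5), the set $K\setminus Z$ lies in a member of $\mathcal F$. ∎

### 2.4 The general case

*Proof of Theorem 2.* Take $F$ from Lemma 1, and treat the components of $G-F$ as follows.

- Put the components with one vertex into $Z$.
- Group the other components of weight at most $\eta$ into at most $\eta^{-1}+1$ sets of weight at most $2\eta$.
- Apply Proposition 1 to each remaining component, and add its sparse set to $Z$. There are fewer than $\eta^{-1}$ such components.

Distinct components are anticomplete, so $Z$ is $\eta^{50}$-sparse. Form $\mathcal F$ by adding $F$ to each group, to each set supplied by Proposition 1, and to the empty set. This gives at most $\eta^{-119}+\eta^{-1}+2\le\eta^{-120}$ sets of weight at most $12\eta$. The conclusion follows because $K\setminus F$ lies in a single component. ∎

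We use the theorem through the following consequence.

**Corollary 1.** *Let $G$ have no odd hole, and let $t\ge7$ and $t'\ge1$ be integers. Suppose both players know a weighting $w$ and a $2^{-25t}$-sparse set $A$, and one player holds a clique $K$. After this player sends at most $10t'$ bits, both know sets $Z,E\subseteq A$ such that*
$$K\cap A\subseteq Z\cup E,\qquad Z\text{ is }2^{-t'}\text{-sparse},\qquad w(E)\le24\cdot2^{-t}.$$

*Proof.* Put $Z_0=A$ and $\eta_i=2^{-2^it}$. We maintain that $Z_i$ is $\eta_i^{25}$-sparse. While $25\cdot2^it<t'$, apply Theorem 2 to $G[Z_i]$ with parameter $\eta_i$, and call its sparse set $Z_{i+1}$. The player names a container for $(K\cap Z_i)\setminus Z_{i+1}$, using $120\cdot2^it$ bits.

Let $Z$ be the last sparse set, and let $E$ be the union of the named containers. The total cost is at most $240t'/25\le10t'$. Moreover $w(E)\le\sum_i12\eta_i\le24\cdot2^{-t}$. ∎

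When $G$ is perfect, (P1) allows Alice to apply Corollary 1 in $G$ and Bob to apply it in $\bar G$.

## 3 Sparse sets in perfect graphs

### 3.1 Finding a sparse set

We need one case of Rödl's theorem [Röd86]. For every $\varepsilon>0$ there is $\gamma\in(0,1]$ with the following property. Every graph on $N$ vertices with no induced 5-cycle has a set $X$ of at least $\gamma N$ vertices on which the graph or its complement has at most $\varepsilon\binom{|X|}2$ edges.

**Lemma 4.** *There is an absolute constant $\beta\in(0,1)$ such that every nonempty perfect graph $G=(V,E)$ with a weighting $w$ has a set $A$ with $w(A)\ge\beta w(V)$ that is $2^{-175}w(A)$-sparse in $G$ or in $\bar G$.*

*Proof.* Normalize so that $w(V)=1$, and let $N$ be a common denominator of the weights. Replace each vertex $v$ by $Nw(v)$ pairwise nonadjacent copies. The new graph has no induced 5-cycle, since no two vertices of a 5-cycle have the same neighborhood.

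Apply Rödl's theorem with $\varepsilon=2^{-177}$. Let $p_v$ be the fraction of the copies of $v$ that lie in $X$, and put $a=\sum_vp_vw(v)\ge\gamma$. For adjacency in one of $G$ and $\bar G$, which we now fix,
$$\sum_{(u,v)\text{ adjacent}}p_up_vw(u)w(v)\le\varepsilon a^2,$$
where the sum is over ordered pairs.

Form $A_0$ by including each $v$ independently with probability $p_v$. Let
$$A=\{v\in A_0:w(N(v)\cap A_0)\le2\varepsilon a\}.$$
By Markov's inequality, $\mathbb E\,w(A)\ge a-\varepsilon a^2/(2\varepsilon a)=a/2$. Choose an outcome with $w(A)\ge a/2$. This set is $2\varepsilon a$-sparse, and $2\varepsilon a\le2^{-175}w(A)$. Take $\beta=\gamma/2$. ∎

### 3.2 Merging sparse sets

The next lemma is an approximate form of (P2). We color a random sample and extend the coloring to most of the graph. This way of using a sample comes from property testing [GGR98, BS23], and the encoding of a stable set by a small subset goes back to Kleitman and Winston [KW82].

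**Lemma 5.** *Let $G$ be perfect, with a weighting $w$. Let $k\ge1$, and let $\theta\le(100k)^{-2}$ be the reciprocal of a positive integer. Suppose $A_1,\dots,A_{2k}$ are $\theta^7$-sparse, and let $a(v)$ be the number of these sets that contain $v$. Then there are $\theta$-sparse sets $W_1,\dots,W_k$ such that every vertex $v$ outside a set of weight at most $\theta$ lies in at least $\lfloor a(v)/2\rfloor$ of them.*

*Proof.* By adding an isolated vertex if necessary, assume that $w(V)=1$. For $T\subseteq V$, define
$$W(T)=\{v\notin N(T)\;:\;w(N(v)\setminus N(T))\le\theta\}.$$
This set is $\theta$-sparse, because it is disjoint from $N(T)$.

Every stable set $I$ lies in $W(T)$ for some $T\subseteq I$ with $|T|\le1/\theta$. To see this, start with $T=\emptyset$ and add vertices of $I$ as long as one of them increases $w(N(T))$ by more than $\theta$.

For sets $T_1,\dots,T_k$, let $E(T_1,\dots,T_k)$ consist of the vertices $v$ that lie in fewer than $\lfloor a(v)/2\rfloor$ of the sets $W(T_i)$. Draw $m=\theta^{-3}$ vertices independently according to $w$, and let $X$ be the set of vertices drawn. We claim that both of the following hold with positive probability.

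1. Each set $X\cap A_i$ is stable.
2. Whenever $T_1,\dots,T_k\subseteq X$ have size at most $1/\theta$ and $w(E(T_1,\dots,T_k))>\theta$, the set $X$ meets $E(T_1,\dots,T_k)$.

The first property fails with probability at most $\binom m2\cdot2k\theta^7\le k\theta\le1/100$.

For the second, specify each $T_i$ by a set of at most $1/\theta$ positions in the sample. There are at most $(m+1)^{k/\theta}$ choices. Condition on the draws in the chosen positions. At least $m-k/\theta$ independent draws remain, and they all miss a given set of weight above $\theta$ with probability at most $e^{k-\theta^{-2}}$. So the second property fails with probability at most
$$\exp\big(4k\theta^{-1}\ln(1/\theta)+k-\theta^{-2}\big)\le\exp(-\theta^{-2}/2).$$
Here we used $k\le\theta^{-1/2}/100$ and $\ln(1/\theta)\le\theta^{-1/2}$. This proves the claim.

Fix a sample with both properties. A clique of $G[X]$ meets each $A_i$ at most once, so the sum of $\lfloor a(v)/2\rfloor$ over the clique is at most $k$. By (P2), there are stable sets $I_1,\dots,I_k\subseteq X$ that cover each $v\in X$ at least $\lfloor a(v)/2\rfloor$ times.

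Choose $T_i\subseteq I_i$ of size at most $1/\theta$ with $I_i\subseteq W(T_i)$. Then $E(T_1,\dots,T_k)$ misses $X$, so it weighs at most $\theta$ by the second property. Take $W_i=W(T_i)$. ∎

## 4 The protocol

### 4.1 Definitions

Fix a perfect graph $G=(V,E)$ on $n\ge4$ vertices. Alice holds a clique $K$ and Bob holds a stable set $S$. With $\beta$ from Lemma 4, put
$$J=\lceil\log\log n\rceil,\qquad k=\lceil16J/\beta\rceil.$$
For $0\le j\le J$, put
$$s_j=2^jk,\qquad p_j=2^j(4J-2j).$$
These parameters satisfy $2^{j+1}J\le p_j\le s_j$.

**Definition 3.** Let $w$ be a weighting of $U\subseteq V$. A *cover of level $j$* for $(U,w)$ consists of subsets $U',A_1,\dots,A_k,B_1,\dots,B_k$ of $U$ with the following properties.

- **(a)** $K\cap S\cap U\subseteq U'$.
- **(b)** Each $A_i$ is $2^{-702s_j}$-sparse in $G$, and each $B_i$ is $2^{-702s_j}$-sparse in $\bar G$.
- **(c)** If $f(v)$ is the number of the $2k$ sets $A_i,B_i$ that contain $v$, then
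$$\sum_{v\in U'}w(v)\,2^{-2^jf(v)}\le2^{-p_j}.$$

The set $U'$ holds the remaining candidates for the common vertex of $K$ and $S$. The sum in (c) is a multiplicative weights potential; see [AHK12]. It is small when most candidates are covered many times.

**Proposition 2.** *For every $j\le J$ and every pair $(U,w)$ known to both players, there is a deterministic protocol with at most*
$$c_j=14040\,(j+1)\,2^jk^2$$
*bits, after which both players know a cover of level $j$ for $(U,w)$.*

We prove this by induction on $j$ in the next two subsections. Whenever an earlier result supplies an object from shared data, the players use a choice agreed in advance.

### 4.2 The first level

Start with $U'=U$ and with all sets $A_i,B_i$ empty. The protocol has $k$ rounds. At the start of round $i$, define
$$u(v)=w(v)2^{-f(v)}\qquad(v\in U'),$$
where $f$ counts the sets chosen so far. If $U'$ is empty, the round does nothing.

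Otherwise Lemma 4 gives $A\subseteq U'$ with $u(A)\ge\beta u(U')$ that is $2^{-175}$-sparse, in $G$ or in $\bar G$, for the weighting $u/u(A)$ of $A$. Alice speaks in the first case and Bob in the second. The speaker applies Corollary 1 with $t=7$ and $t'=703k$, obtaining sets $Z$ and $E$. The players set $A_i=Z$ if Alice spoke and $B_i=Z$ if Bob spoke. They delete $A\setminus(Z\cup E)$ from $U'$.

No deleted vertex lies in $K\cap S$, so (a) holds. On $A$ we have $w\le2^ku\le2^ku/u(A)$. Hence $Z$ is $2^{-702k}$-sparse for $w$, which is (b).

The round halves $u$ on $Z$, and $u(E)\le u(A)/4$. So the new value of the potential is at most
$$u(U')-u(A)+\tfrac12u(Z)+u(E)\le(1-\beta/4)\,u(U'),$$
where all terms refer to the start of the round. After $k$ rounds the potential is at most $e^{-\beta k/4}\le2^{-4J}=2^{-p_0}$, which is (c). The total cost is at most $7030k^2\le c_0$.

### 4.3 Doubling the precision

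Assume Proposition 2 at a level $j<J$, and write $\lambda=2^j$, $s=s_j$ and $p=p_j$. The protocol at level $j+1$ has three stages.

**Two recursive calls.** Compute a cover of level $j$ for $(U,w)$, with candidate set $U_1$ and counting function $f_1$. By (c), the function
$$w_1(v)=2^{\,p-\lambda f_1(v)}\,w(v)$$
is a weighting of $U_1$. Compute a cover of level $j$ for $(U_1,w_1)$, with candidate set $U_2$ and counting function $f_2$. Then $K\cap S\cap U\subseteq U_2$, and
$$\sum_{v\in U_2}w(v)\,2^{-\lambda(f_1(v)+f_2(v))}\le2^{-2p}. \tag{8}$$

Since $\lambda f_1\le2s$, we have $w\le2^{2s}w_1$ on $U_1$. For the original weighting $w$, the two calls therefore give $2k$ sets that are $2^{-700s}$-sparse in $G$, and $2k$ sets that are $2^{-700s}$-sparse in $\bar G$.

**Merging.** Let $\theta=2^{-100s}$. Since $s\ge k\ge16$, we have $\theta\le(100k)^{-2}$. Apply Lemma 5 to the first family in $G[U]$ and to the second in $\bar G[U]$. This produces $k$ sets of each kind, all $2^{-100s}$-sparse.

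Each application loses at most $1/2$ through rounding. Thus every vertex $v$ outside two exceptional sets, of total weight at most $2\theta$, lies in at least
$$\tfrac12\big(f_1(v)+f_2(v)\big)-1 \tag{9}$$
of the $2k$ merged sets.

**Restoring sparsity.** To each merged set $W$, the appropriate player applies Corollary 1 with
$$t=4s,\qquad t'=1404s=702s_{j+1}.$$
This gives sets $Z_W,E_W\subseteq W$. The sets $Z_W$ are the sets $A_i,B_i$ of the new cover. Its candidate set $U'$ is obtained from $U_2$ by deleting $W\setminus(Z_W\cup E_W)$ for every $W$. Properties (a) and (b) follow directly from Corollary 1.

To check (c), let $E_*$ be the union of the sets $E_W$ and the two exceptional sets from the merging stage. Then
$$w(E_*)\le2\cdot2^{-100s}+48k\cdot2^{-4s}\le2^{-2s}\le2^{-2p}.$$
A vertex of $U'\setminus E_*$ lies in $Z_W$ whenever it lies in $W$. Its new count $f(v)$ is therefore at least the quantity (9). Using (8), we get
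$$\sum_{v\in U'}w(v)\,2^{-2\lambda f(v)}\le2^{2\lambda-2p}+w(E_*)\le2^{4\lambda-2p}=2^{-p_{j+1}}.$$

The total cost is at most $2c_j+2k\cdot14040s=c_{j+1}$. This completes the proof of Proposition 2. ∎

### 4.4 Proof of Theorem 1

Let $\ell\ge0$ be the least integer with $2^{\ell+1}J>\log n$. Then
$$\ell\le J,\qquad 2^\ell J\le\log n,\qquad s_\ell\ge p_\ell>\log n.$$
Give every vertex weight $1/n$, and compute a cover of level $\ell$ for $V$.

Since $2^{-702s_\ell}<1/n$, property (b) says that each $A_i$ is a stable set and each $B_i$ is a clique. Since $2^{-p_\ell}<1/n$, property (c) forces $f(v)\ge1$ for all $v\in U'$. By (a),
$$K\cap S\subseteq A_1\cup\dots\cup A_k\cup B_1\cup\dots\cup B_k.$$

Alice now announces each set $K\cap A_i$, and Bob announces each set $S\cap B_i$. Each of these sets has at most one vertex. For every announced vertex, the other player says whether it belongs to their own set. This determines $K\cap S$ with $O(k\log n)$ further bits.

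Since $k=O(J)$, the total communication is
$$O\big((\ell+1)2^\ell k^2+k\log n\big)=O(J^2\log n).$$
The bounds on nonnegative rank and extension complexity follow from (2) and (1). ∎

## 5 Comparison with lower bounds on nonnegative rank

### 5.1 Combinatorial bounds

The Boolean rank $\operatorname{rank}_B(M)$ is the least number of rectangles of positive entries that cover the support of $M$. For $M_G$ it has a graph-theoretic meaning. A *clique–stable set separator* is a family of vertex sets such that, for every clique $K$ and stable set $S$ with $K\cap S=\emptyset$, some member contains $K$ and misses $S$. Whether perfect graphs have separators of polynomial size is studied in [BLT14, LT16].

**Corollary 2.** *Every perfect graph on $n\ge4$ vertices has a clique–stable set separator of size $n^{O((\log\log n)^2)}$.*

*Proof.* Each transcript of the protocol that ends with the answer "disjoint" corresponds to a rectangle $\mathcal K\times\mathcal S$ of disjoint pairs. The union of the cliques in $\mathcal K$ misses every member of $\mathcal S$. These unions form a separator. ∎

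### 5.2 The self-scaled bound

Fawzi and Parrilo [FP14] define
$$\tau_+(M)=\max\{L(M)\;:\;L\text{ linear},\ L(R)\le1\text{ whenever }\operatorname{rank}R\le1\text{ and }0\le R\le M\}.$$
They prove that $\tau_+(M)$ lies between the fractional rectangle cover number and $\operatorname{rank}_+(M)$. The matrix $M_G$ has at most $4^n$ entries. Lovász's bound on the ratio between integral and fractional covers [Lov75] therefore gives
$$\frac{\operatorname{rank}_B(M_G)}{1+2n}\le\tau_+(M_G)\le\operatorname{rank}_+(M_G).$$

Balodis, Ben-David, Göös, Jain and Kothari [BBG+21] constructed graphs with
$$\log\operatorname{rank}_B(M_G)\ge\frac{\log^2n}{(\log\log n)^{O(1)}}.$$
Over all graphs, the largest values of $\log\tau_+(M_G)$ and $\log\operatorname{rank}_+(M_G)$ are thus $(\log n)^{2-o(1)}$. By Theorem 1, both are at most $(\log n)^{1+o(1)}$ over perfect graphs. In particular, the matrices of [BBG+21] cannot be realized inside $M_G$ for perfect graphs $G$ of polynomially related size.

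## 6 Summary and conclusion

We have shown that stable set polytopes of perfect graphs have linear formulations of size $n^{O((\log\log n)^2)}$. We have also determined the communication complexity of the clique versus stable set problem on these graphs up to a factor $(\log\log n)^2$. These results concern size and communication; we make no claim about the time needed to construct the formulation.

Theorem 1 stops short of the polynomial bound that Yannakakis asked for. One factor $\log\log n$ is the number of levels in the recursion. The other is the number $k$ of sets kept at each level, which has to absorb the rounding loss in (9) at every level. A polynomial bound along these lines would need to remove both.
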